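\documentclass{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{When is the outer automorphism group of a free product CAT(0)?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Lyman determined when the spine of Outer Space for a free product
  has an invariant piecewise-Euclidean or piecewise-hyperbolic CAT(0) metric.
  We show that the same list decides when the spine has an invariant complete CAT(0) metric of any kind.
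  For free products of finite and cyclic groups, it also decides when the outer automorphism group
  acts geometrically on any CAT(0) space at all.
  In particular, the outer automorphism group of a free product of at least four groups of order two
  is not CAT(0), which answers a question of Ruane.
  The method also shows that the mapping class group of the five-punctured sphere is not CAT(0),
  although it has a CAT(0) subgroup of index five.
\end{abstract}

\section{Introduction}

Call a group \emph{CAT$(0)$} if it acts geometrically
(properly, cocompactly and by isometries) on a proper CAT$(0)$ space.
A natural model for a group can fail to be CAT$(0)$ while some other model succeeds.
Our first theorem says that this does not happen for the spine of Outer Space
of a free product of finite and cyclic groups.
Throughout,
\[
  G = A_1 * \cdots * A_n * F_k, \qquad n + k \ge 1,
\]
where the $A_i$ are nontrivial groups and $F_k$ is free of rank $k$. We put
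\[
  \mathcal{E} = \{(1,0),\ (2,0),\ (3,0),\ (0,1),\ (1,1),\ (2,1),\ (0,2)\}.
\]

\begin{THM}\label{thmA}
  Suppose the $A_i$ are finite. Then $\out(G)$ is a CAT$(0)$ group if and only if $(n,k) \in \mathcal{E}$.
\end{THM}

Write $W_n$ for the free product of $n$ groups of order two. Here is what was known.
\begin{enumerate}
\item For $(n,k) = (2,1)$, Lyman~\cite{Lyman} showed that $\out(G)$ acts geometrically
  on a CAT$(0)$ $2$-complex. For the other pairs in $\mathcal{E}$ the group is virtually free.
  Our contribution is the ``only if'' direction.
\item For $k \ge 3$, neither $\aut(F_k)$ nor $\out(F_k)$ is CAT$(0)$,
  by Gersten~\cite{Gersten} and Bridson--Vogtmann~\cite{BV95}.
\item Ruane asked whether $\out(W_n)$ is CAT$(0)$ for $n \ge 4$; see~\cite[Question 1]{LymanThesis}.
  Cunningham~\cite{Cunningham} ruled out invariant piecewise-Euclidean and piecewise-hyperbolic
  CAT$(0)$ metrics on McCullough--Miller space, leaving the question open for both $\out(W_n)$ and $\aut(W_n)$.
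\item The group $\aut(W_3)$ is CAT$(0)$, by Piggott--Ruane--Walsh~\cite{PRW}.
\end{enumerate}
Theorem~\ref{thmA} and Corollary~\ref{autcor} settle these questions:
each of $\out(W_n)$ and $\aut(W_n)$ is CAT$(0)$ exactly when $n \le 3$.

Now let the $A_i$ be arbitrary, let $\mathscr{A}$ be the set of their conjugacy classes,
and let $L$ be the spine of reduced Outer Space for $(G,\mathscr{A})$.
The main theorem of~\cite{Lyman} states that $L$ has an $\out(G,\mathscr{A})$-invariant
CAT$(0)$ metric \emph{making each simplex Euclidean or hyperbolic} exactly when $(n,k) \in \mathcal{E}$.
We remove the condition on simplices.

\begin{THM}\label{thmB}
  Let the $A_i$ be arbitrary nontrivial groups.
  The complex $L$ has a complete $\out(G,\mathscr{A})$-invariant CAT$(0)$ metric
  inducing its usual metric topology if and only if $(n,k) \in \mathcal{E}$.
\end{THM}

The metrics of~\cite{Lyman} have finitely many shapes of cell, so they are complete and induce this topology.
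Thus Theorem~\ref{thmB} contains Lyman's negative result.

Outside $\mathcal{E}$, the spine has dimension at least three
except when $(n,k)$ is $(4,0)$ or $(1,2)$.
Away from these two cases the obstruction survives in finite-index subgroups.

\begin{THM}\label{thmC}
  Suppose the $A_i$ are finite and $(n,k) \notin \mathcal{E} \cup \{(4,0),(1,2)\}$.
  Then no finite-index subgroup of $\out(G)$ is CAT$(0)$.
\end{THM}

We do not know whether $\out(G)$ has a CAT$(0)$ subgroup of finite index in the two remaining cases.
Our arguments there use torsion, and the next theorem shows that torsion can make a real difference.

\begin{THM}\label{thmD}
  The mapping class group of the sphere with five punctures is not CAT$(0)$,
  but it has a CAT$(0)$ subgroup of index five.
\end{THM}

The subgroup is the four-strand braid group modulo its center, which is CAT$(0)$ by Brady~\cite{Brady}.
So a virtually CAT$(0)$ group need not be CAT$(0)$.
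This was recorded as a long-standing open question in~\cite{AHV}.

The proofs begin by computing angles between commuting isometries from relations in the group.
This idea is due to Gersten~\cite{Gersten}, and was applied to Dehn twists
by Kapovich--Leeb~\cite{KapovichLeeb} and Bridson~\cite{Bridson}.
Crisp and Paoluzzi~\cite{CrispPaoluzzi} studied the rigidity of low-dimensional CAT$(0)$ structures
for the four-strand braid group.
In the two-dimensional cases we need a further step.
We find two elements that preserve a tree-like convex subset, so that their attracting points are at angle $\pi$.
We then join them by a chain of commuting elements whose angles add up to less than $\pi$.
For $\out(W_4)$ the sum is $2\arccos(1/\sqrt{6}) + \pi/4$, about $176.8^\circ$.

Section~\ref{complexsection} describes $L$ and some fixed sets in it,
and Section~\ref{anglesection} develops the calculus of angles.
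Theorems~\ref{thmA} and~\ref{thmB} are proved together in Section~\ref{mainsection},
and Theorems~\ref{thmC} and~\ref{thmD} in Section~\ref{virtualsection}.

\section{The complex}\label{complexsection}

This section collects what we need about $L$. Nonpositive curvature plays no role in it.

\subsection{Trees and twists}

A vertex of $L$ is a minimal simplicial $G$-tree $T$, up to equivariant isomorphism,
with trivial edge stabilizers and whose nontrivial vertex stabilizers are the conjugates of the $A_i$.
In the quotient graph of groups, vertices of valence at most two must have nontrivial group,
and each separating edge must have a nontrivial vertex group on both sides.
Simplices are chains of collapses.
The complex $L$ is finite-dimensional and contractible~\cite{GuirardelLevitt,Clay}; see~\cite[Section 2]{Lyman}.
Its \emph{usual metric topology} is that of the path metric in which all simplices are regular with unit edges.
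We write $L(G)$ when the group needs to be named.

The class of an automorphism $\Phi$ fixes $T$ exactly when $T$ has an automorphism $f$ with
$f(gx) = \Phi(g)f(x)$. Since the action preserves the collapse order,
the fixed set $L^K$ of any subgroup $K$ is a subcomplex.

Call an automorphism \emph{pure} if it restricts on each $A_i$ to conjugation by an element of $G$.
Let $\Gamma = \Gamma(G) \le \out(G,\mathscr{A})$ be the group of pure outer automorphisms.
It has finitely many orbits of simplices in $L$.
If the $A_i$ are finite, then $\Gamma$ has finite index in $\out(G)$ and acts geometrically on $L$.
We compose automorphisms from right to left and write $\ad(g)$ for $x \mapsto gxg^{-1}$.
We often use one symbol for an automorphism and its outer class.

\paragraph{Twists.}
Fix a basis of $F_k$. By a \emph{factor} we mean one of the $A_i$ or the cyclic group on a basis element.
Write $G = H * B$, where $B$ is a factor and $H$ is the product of the others.
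For $w \in H$, let $\chi_B(w)$ be the identity on $H$ and $b \mapsto w^{-1}bw$ on $B$.
We abbreviate $\chi_{A_m}$ to $\chi_m$.
If $B = \langle s \rangle$ for a basis element $s$, we also have
$\lambda(w)\colon s \mapsto w^{-1}s$ and $\rho(w)\colon s \mapsto sw$, both the identity on $H$.
The maps $\chi_B$, $\lambda$ and $\rho$ are homomorphisms from $H$.
If $\psi$ is an automorphism of $H$, extended by the identity on $B$, then
\begin{equation}\label{conjugation}
  \psi\,\chi_B(w)\,\psi^{-1} = \chi_B(\psi(w)),
\end{equation}
and likewise for $\lambda$ and $\rho$.

Let $v_i$ be the vertex of $L$ whose graph of groups has a central vertex with group $A_i$,
an edge to each other $A_j$, and a loop for each basis element.
It is fixed by $\chi_B(a)$, $\lambda(a)$ and $\rho(a)$ for all $a \in A_i \le H$.
It is also fixed by any automorphism that preserves every $A_j$ and fixes $F_k$ pointwise.

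\begin{lem}\label{twistlemma}
  Suppose $A_1 \le H$ and $w \in H$ is not conjugate into any $A_i$.
  Then the orbits of $\chi_B(w)$ in the $1$-skeleton of $L$ grow linearly.
  In particular $\chi_B(w)$ has infinite order and fixes no point of $L$.
\end{lem}

\begin{proof}
  Let $T$ be a vertex of $L$, and order the axis of $w$ in $T$ in the direction of translation.
  Let $p$ be the projection to this axis of the vertex fixed by $A_1$.
  Let $q$ be the projection of the vertex fixed by $B$ or,
  if $B = \langle s \rangle$ for a basis element $s$, of the attracting end of $s$.
  That end is not an end of the axis, since otherwise $[s,w] \ne 1$ would fix an edge.
  Let $m(T)$ be the largest integer $m$ with $w^m p \le q$.
  A collapse map is monotone on the axis and commutes with these projections, so it changes $m(T)$ by at most one.
  Precomposing the action with $\chi_B(w)$ preserves the axis and $p$, and replaces $q$ by $w^{-1}q$.
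  So it lowers $m(T)$ by one.
\end{proof}

\subsection{Some fixed sets}

\begin{lem}\label{leaflemma}
  Suppose $k = 0$ and $n \ge 3$, and put $H = A_1 * \cdots * A_{n-1}$ and $K = \chi_n(A_1)$.
  For each nontrivial $a \in A_1$, the fixed set of $\chi_n(a)$ in $L(G)$ is $L^K$.
  Its vertices are obtained from those of $L(H)$ by joining a vertex with group $A_n$
  to the vertex with group $A_1$ by one edge. This identifies $L^K$ with $L(H)$.
\end{lem}

\begin{proof}
  The trees described are fixed by $K$. They span a copy of $L(H)$, because the new edge is never collapsible.

  Conversely, suppose $\Phi = \chi_n(a)$ fixes $T$, with associated automorphism $f$.
  Let $p_i$ be the vertex fixed by $A_i$, and let $S$ be the convex hull of the $H$-orbits of $p_1,\ldots,p_{n-1}$.
  Then $f$ fixes $S$ pointwise and $f(p_n) = a^{-1}p_n$.
  Let $I$ be the shortest arc from $S$ to $p_n$.
  Both $f(I)$ and $a^{-1}I$ are the shortest arc from $S$ to $a^{-1}p_n$.
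  Hence $f = a^{-1}$ on $I$, and the initial point of $I$ is fixed by $a$. Thus $I = [p_1,p_n]$.

  Suppose $\epsilon$ and $g\epsilon$ are edges of $S \cup I$.
  We use $f(g\epsilon) = \Phi(g)f(\epsilon)$ and the triviality of edge stabilizers.
  \begin{enumerate}
  \item If both lie in $S$, then $\Phi(g) = g$, so $g \in H$ by normal forms.
  \item If $\epsilon \subset S$ and $g\epsilon \subset I$, then $\Phi(g) = a^{-1}g$.
    Retracting $G$ onto $A_1$ shows that this is impossible.
  \item If both lie in $I$, then $g$ is fixed by $\ad(a)\Phi$,
    which is $\ad(a)$ on $H$ and the identity on $A_n$. So $g \in A_1 * A_n$.
    The translates of $I$ under this group form an embedded copy of its Bass--Serre tree,
    because they do not fold at $p_1$ or $p_n$. Hence $g = 1$.
  \end{enumerate}
  Let $T'$ be the Bass--Serre tree of the graph of groups obtained from the quotient of $S$ by $H$
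  by attaching a copy of $I$ at the vertex of $A_1$, with group $A_n$ at its far end.
  By the three cases, the natural map $T' \to T$ is injective on edges, hence injective.
  It is onto because $T$ is minimal.
  As $T$ has no valence-two vertices with trivial stabilizer,
  $I$ is a single edge and $S$ is a vertex of $L(H)$.
\end{proof}

The identification is equivariant for pure automorphisms of $H$ that fix $A_1$ pointwise,
extended by the identity on $A_n$. These commute with $K$ by~\eqref{conjugation}.

\begin{lem}\label{threefactors}
  Let $H = A_1 * A_2 * A_3$ and let $a_i \in A_i$ be nontrivial.
  Then $\chi_3(a_1a_2)$ and $\chi_1(a_2a_3)$ act hyperbolically on the tree $L(H)$,
  with distinct attracting ends.
\end{lem}

\begin{proof}
  The vertices $v_1$, $v_2$, $v_3$ lie in distinct $\Gamma(H)$-orbits
  and are adjacent to a vertex $v_0$ whose graph is a tripod.
  The element $\chi_3(a_i)$, for $i = 1,2$, fixes $v_i$, and by Lemma~\ref{leaflemma} it does not fix $v_0$.
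  So the product of these two elements is hyperbolic, and its axis is a union of translates of $[v_1,v_2]$.
  In the same way the axis of $\chi_1(a_2a_3)$ is a union of translates of $[v_2,v_3]$.
  Every subray of the second axis meets the orbit of $v_3$, and the first axis misses that orbit.
\end{proof}

When $G = A * F_2$, killing $A$ and abelianizing gives a homomorphism $\Gamma \to \GL_2(\mathbb{Z})$.
The stabilizer of a vertex of $L$ has finite image,
since it acts through automorphisms of the quotient graph.

\begin{lem}\label{involutions}
  Let $G = A * F_2$. Suppose the image in $\GL_2(\mathbb{Z})$ of an involution $\iota \in \Gamma$
  is nontrivial but congruent to the identity modulo $2$. Then $L^\iota$ is a tree.
\end{lem}

\begin{proof}
  The quotient graphs have rank two and no separating edges.
  Each is a rose or a theta graph, with the vertex of $A$ placed anywhere on it,
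  and so has two, three or four edges.
  A $2$-simplex of $L$ therefore consists of a theta graph with one edge subdivided by the vertex of $A$,
  together with two edges that form a spanning tree and are collapsed in a specified order.

  An element fixing this simplex induces a graph automorphism preserving each of the two edges.
  At least one of them contains the vertex of $A$, so all three vertices are fixed.
  The automorphism is thus trivial or exchanges the two unsubdivided edges.
  It acts on first homology either trivially or nontrivially modulo $2$.
  Hence $\iota$ fixes no $2$-simplex, and $L^\iota$ has dimension at most one.

  By Smith theory, the fixed subcomplex of an involution of a finite-dimensional contractible complex
  has the mod $2$ homology of a point~\cite[Section VII.10]{Brown}. So $L^\iota$ is a tree.
\end{proof}

To tell ends apart in these trees, we will use the following fact.
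If two hyperbolic automorphisms of a tree have the same attracting end, then their commutator fixes a point.

\section{Angles at infinity}\label{anglesection}

In this section $X$ is a complete CAT$(0)$ space. Our reference for such spaces is~\cite{BH}.

\subsection{Commuting isometries}

The boundary $\partial X$ carries the angular metric $\angle$, with values in $[0,\pi]$.
If $c$ and $c'$ are rays from $x$, then $\angle(c(\infty),c'(\infty))$ is the limit of
the comparison angles $\overline{\angle}_x(c(r),c'(r'))$ as $r,r' \to \infty$~\cite[II.9.5, II.9.8]{BH}.
The two ends of a geodesic line are at angle $\pi$.

For an isometry $g$, put $\|g\| = \lim_j d(x,g^jx)/j$.
If $\|g\| > 0$, there is a unique point $g^+ \in \partial X$ such that the ray $c$ from $x$ to $g^+$ satisfies
$d(g^jx, c(j\|g\|)) = o(j)$, by Karlsson--Margulis~\cite[Theorem 2.1]{KarlssonMargulis}.
It does not depend on $x$. If $g$ has an axis, as it does in a geometric action, $g^+$ is the attracting end of the axis.
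We write $\angle(g,h)$ for $\angle(g^+,h^+)$ and define
\[
  \langle g,h \rangle = \|g\|\,\|h\|\cos\angle(g,h),
\]
with $\langle g,h \rangle = 0$ if $\|g\| = 0$ or $\|h\| = 0$.
This pairing is symmetric and invariant under simultaneous conjugation, and $\langle g,g \rangle = \|g\|^2$.
It can be computed in any closed convex subset invariant under $g$ and $h$.
The next lemma is standard for semisimple isometries.

\begin{lem}\label{pairing}
  The map $h \mapsto \langle g,h \rangle$ is a homomorphism from the centralizer of $g$ to $\mathbb{R}$.
\end{lem}

\begin{proof}
  We may assume $\|g\| > 0$. Let $c$ be the ray from $x$ to $g^+$,
  with Busemann function $b(y) = \lim_r (d(c(r),y) - r)$.
  The centralizer fixes $g^+$, so $\beta(h) = b(y) - b(hy)$ is independent of $y$ and is a homomorphism.
  Thus $\beta(h) = -\lim_j b(h^jx)/j$.
  Since $b$ is $1$-Lipschitz, this vanishes if $\|h\| = 0$.
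  Otherwise it equals $-\|h\|\lim_{r'} b(c'(r'))/r'$, where $c'$ is the ray from $x$ to $h^+$.
  The law of cosines gives $b(c'(r')) = -r'\lim_r \cos\overline{\angle}_x(c(r),c'(r'))$.
  So $\beta(h) = \|h\|\cos\angle(g,h)$, and $\langle g,h \rangle = \|g\|\beta(h)$ in both cases.
\end{proof}

It follows that for commuting $g$ and $h$,
\begin{equation}\label{cosines}
  \|gh\|^2 = \|g\|^2 + 2\langle g,h \rangle + \|h\|^2.
\end{equation}
If moreover $\|g\| = \|h\| > 0$ and $\|gh\| > 0$, then $\angle(g,gh) = \angle(h,gh) = \frac12\angle(g,h)$.

\subsection{Tame actions}

The following definition isolates what Theorems~\ref{thmA} and~\ref{thmB} have in common.

\begin{defn}
  An isometric action of $\Gamma$ on $X$ is \emph{tame} if it satisfies two conditions.
  \begin{enumerate}
  \item[(T1)] Every subgroup that fixes a point of $L$ fixes a point of $X$.
  \item[(T2)] Suppose $K \le \Gamma$ and $L^K$ is a tree.
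    If $g$ and $h$ normalize $K$ and act hyperbolically on $L^K$ with distinct attracting ends,
    then $\|g\|, \|h\| > 0$ and $\angle(g,h) = \pi$.
  \end{enumerate}
\end{defn}

Part (1) of the next lemma is well known; compare Ruane~\cite{Ruane}.

\begin{lem}\label{geometric}
  Let a group $\Lambda$ act geometrically on a proper metric space $Y$.
  \begin{enumerate}
  \item If $K \le \Lambda$ has a fixed point, then its normalizer $N(K)$ acts geometrically on $Y^K$.
  \item Suppose $Y$ is CAT$(0)$ and $\Lambda$ also acts geometrically on a tree.
    If $g,h \in \Lambda$ are hyperbolic on the tree with distinct attracting ends,
    then $\|g\|, \|h\| > 0$ and $\angle(g,h) = \pi$ in $Y$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (1) Choose a compact set $D$ with $\Lambda D = Y$. If $gD$ meets $Y^K$, then $g^{-1}Kg$ fixes a point of $D$.
  Only finitely many subgroups do so. Hence these $g$ lie in finitely many cosets $N(K)g_i$.

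  (2) The space $Y$ is equivariantly quasi-isometric to the tree.
  So it is Gromov hyperbolic, the lengths are positive, and $g^+ \ne h^+$.
  Distinct boundary points of a proper hyperbolic geodesic space are joined by a geodesic line.
\end{proof}

\begin{prop}\label{tame}
  Suppose that either
  \begin{enumerate}
  \item[(a)] the $A_i$ are finite and $\Gamma$ acts geometrically on a proper CAT$(0)$ space $X$, or
  \item[(b)] $X$ is $L$ with a complete $\Gamma$-invariant CAT$(0)$ metric inducing its usual metric topology.
  \end{enumerate}
  Then the action is tame, and $\|\chi_B(w)\| > 0$ for every twist as in Lemma~\ref{twistlemma}.
\end{prop}

\begin{proof}
  (a) Point stabilizers in $L$ are finite, and finite groups fix points of $X$. This is (T1).
  If $L^K$ is a tree, then $N(K)$ acts geometrically on it and on the convex set $X^K$,
  so Lemma~\ref{geometric} gives (T2).
  Elements of infinite order have positive translation length in a geometric action.

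  (b) Condition (T1) is immediate. If $L^K$ is a tree, then it is convex and uniquely arcwise connected,
  so every arc in it is a geodesic.
  The axes of $g$ and $h$ in this tree, and the line joining their attracting ends, are therefore geodesic lines.
  This gives (T2).

  Open stars of vertices form an invariant open cover of $L$, and the translates of a finite subcomplex cover $L$.
  By the Lebesgue number lemma, there is $\epsilon > 0$ such that every $\epsilon$-ball lies in an open star.
  Subdividing geodesics shows that the distance between two vertices in the $1$-skeleton
  is bounded by an affine function of their distance in $X$. Now apply Lemma~\ref{twistlemma}.
\end{proof}

\subsection{An inequality for four-strand braids}

Let $\overline{B}_4$ be the four-strand braid group modulo its center,
with standard generators $\sigma_1,\sigma_2,\sigma_3$.

\begin{prop}\label{braid}
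  Let $\overline{B}_4$ act on $X$ by isometries.
  Suppose that $\|\sigma_2\|$, $\|\sigma_1\sigma_3\|$ and $\|\sigma_1\sigma_3^{-1}\|$ are positive
  and that $\angle(\sigma_2,\sigma_1\sigma_3) = \pi$.
  Then $\angle(\sigma_1,\sigma_3) \ge 2\pi/3$.
\end{prop}

\begin{proof}
  The generators are conjugate, so after scaling $\|\sigma_i\| = 1$ for all $i$.
  Put $\theta = \angle(\sigma_1,\sigma_3)$. By~\eqref{cosines}, $0 < \theta < \pi$.
  Let $z = (\sigma_1\sigma_2)^3$ and $y = \sigma_2\sigma_1^2\sigma_2$, so that $z = \sigma_1^2y$.
  The element $z$ commutes with $\sigma_1$ and $\sigma_2$.
  The center of the braid group is generated by $(\sigma_1\sigma_2\sigma_3)^4 = z\sigma_3y\sigma_3$,
  and all four factors on the right commute with $\sigma_1$.
  Pairing with $\sigma_1$ gives
  \[
    0 = \langle \sigma_1,z \rangle + 2\cos\theta + \bigl(\langle \sigma_1,z \rangle - 2\bigr),
    \qquad\text{so}\qquad \langle \sigma_1,z \rangle = 1 - \cos\theta.
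  \]
  Since $\sigma_1$ and $\sigma_2$ are conjugate in the centralizer of $z$,
  we get $\langle \sigma_2,z \rangle = 1 - \cos\theta$ and $\|z\|^2 = 6(1 - \cos\theta)$.
  Hence $\sigma_1$ and $\sigma_2$ make the same angle $\eta$ with $z$, and $\cos\eta = \sin(\theta/2)/\sqrt{3}$.

  The triangle inequality along the chain $\sigma_2,\ z,\ \sigma_1,\ \sigma_1\sigma_3$ reads $\pi \le 2\eta + \theta/2$.
  Therefore $\sin(\theta/2)/\sqrt{3} = \cos\eta \le \sin(\theta/4)$.
  Dividing by $\sin(\theta/4)$ gives $\cos(\theta/4) \le \sqrt{3}/2$, so $\theta \ge 2\pi/3$.
\end{proof}

\section{The proof of Theorems~\ref{thmA} and~\ref{thmB}}\label{mainsection}

For $(n,k) \in \mathcal{E}$, the complex $L$ has an invariant piecewise-Euclidean CAT$(0)$ metric
by~\cite{Lyman}, and the action of $\out(G)$ is geometric when the $A_i$ are finite.
It remains to show that situations (a) and (b) of Proposition~\ref{tame} cannot occur when $(n,k) \notin \mathcal{E}$.

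If $n = 0$, then $k \ge 3$ and $L$ is locally finite, so (b) is a special case of (a).
This case is the theorem of Gersten and Bridson--Vogtmann.
Three cases remain, and we give each a subsection:
$n,k \ge 1$ with $n + k \ge 4$; then $(n,k) = (1,2)$; and finally $k = 0$ with $n \ge 4$.

\subsection{The case $n,k \ge 1$ and $n + k \ge 4$}\label{gerstensection}

Here a variant of Gersten's argument is enough.
Write $G = H * B * \langle s \rangle$, where $s$ is a basis element, $B$ is a factor,
and $H$ is a product of at least two factors, one of them $A_1$.
Choose a nontrivial $u \in A_1$. Choose a nontrivial $v$ in another $A_i \le H$
or, if there is none, in $tA_1t^{-1}$ for a basis element $t \in H$.
Then $w = uv$ is not conjugate into any $A_i$, while $\chi_B(u)$ and $\chi_B(v)$ each fix a point of $L$.

\begin{prop}\label{gersten}
  If an isometric action of $\Gamma$ on a complete CAT$(0)$ space satisfies (T1), then $\|\chi_B(w)\| = 0$.
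\end{prop}

\begin{proof}
  Let $\lambda = \lambda(w)\colon s \mapsto w^{-1}s$ and $e = \chi_B(w)$.
  The element $\lambda$ commutes with $\chi_B(u)$ and $\chi_B(v)$, which have length zero.
  So $\langle \lambda,e \rangle = 0$ by Lemma~\ref{pairing}, and $\|\lambda e\|^2 = \|\lambda\|^2 + \|e\|^2$.
  On the other hand, $\lambda e$ fixes $H$ and $s^{-1}Bs$ pointwise and sends $s$ to $w^{-1}s$.
  Thus $\lambda e = \chi_B(s)\lambda\chi_B(s)^{-1}$, and $\|\lambda e\| = \|\lambda\|$.
\end{proof}

This contradicts the last assertion of Proposition~\ref{tame}.

\subsection{The case of $A * F_2$}\label{ranktwosection}

\begin{prop}\label{ranktwo}
  If $G = A * F_2$, then $\Gamma$ has no tame action.
\end{prop}

\begin{proof}
  Suppose it has one. Let $s,t$ be the basis of $F_2$, and put $H = A * \langle t \rangle$.
  Define $\lambda$ and $\rho$ with respect to $s$,
  and put $\delta(h) = \lambda(h)\rho(h) = \chi_{\langle s \rangle}(h)$ for $h \in H$.
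  Fix a nontrivial $a \in A$. We use two involutions to bound one angle from both sides.

  \emph{Two trees.}
  Consider the following automorphisms, each fixing $A$ and the basis element not shown:
  \begin{equation}\label{braidaction}
    \sigma_1\colon s \mapsto ts, \qquad \sigma_2\colon t \mapsto s^{-1}t, \qquad \sigma_3\colon s \mapsto st.
  \end{equation}
  They satisfy the braid relations, and $\sigma_1\sigma_2\sigma_3$ sends $(s,t)$ to $(t,s^{-1})$, so it has order four.
  We thus obtain a homomorphism $\overline{B}_4 \to \Gamma$, the classical one of~\cite{DFG}.
  The element
  \[
    \iota = (\sigma_1\sigma_3\sigma_2)^2\colon \quad s \mapsto t^{-1}s^{-1}t, \quad t \mapsto t^{-1}
  \]
  is an involution commuting with $\sigma_2$ and $\sigma_1\sigma_3$, and its image in $\GL_2(\mathbb{Z})$ is $-I$.
  By Lemma~\ref{involutions}, $L^\iota$ is a tree.
  The images of $\sigma_2$ and $\sigma_1\sigma_3$ in $\GL_2(\mathbb{Z})$ are nontrivial unipotent matrices,
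  and their commutator has trace $6$. So none of these three elements fixes a point of $L$.
  By (T2), $\sigma_2$ and $\sigma_1\sigma_3$ have positive length and
  \[
    \angle(\sigma_2,\sigma_1\sigma_3) = \pi.
  \]

  Next let $\nu$ invert $s$ and fix $H$. It commutes with $\delta(H)$, and $L^\nu$ is a tree by Lemma~\ref{involutions}.
  None of $t$, $at$ and $[t,at] = tat^{-1}a^{-1}$ is conjugate into $A$.
  By Lemma~\ref{twistlemma}, their images under $\delta$ fix no point of $L$.
  By (T2), $\delta(t)$ and $\delta(at)$ have positive length and
  \begin{equation}\label{deltaangle}
    \angle(\delta(t),\delta(at)) = \pi.
  \end{equation}

  \emph{A short chain.}
  Since $\sigma_1\sigma_3^{-1} = \delta(t)^{-1}$, Proposition~\ref{braid} applies
  and gives $\angle(\sigma_1,\sigma_3) \ge 2\pi/3$.
  Now $\lambda(t) = \sigma_1^{-1}$ and $\rho(t) = \sigma_3$, so by Lemma~\ref{pairing}
  \[
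    \omega := \angle(\lambda(t),\rho(t)) = \pi - \angle(\sigma_1,\sigma_3) \le \pi/3.
  \]
  The automorphism $t \mapsto at$ conjugates the pair $\lambda(t),\rho(t)$ to the pair $\lambda(at),\rho(at)$.
  Hence these four elements have the same length, and $\angle(\lambda(at),\rho(at)) = \omega$.
  The element $\rho(a)$ commutes with $\lambda(t)$ and has length zero by (T1).
  So $\langle \lambda(t),\rho(at) \rangle = \langle \lambda(t),\rho(t) \rangle$,
  and $\angle(\lambda(t),\rho(at)) = \omega$ as well.
  The chain $\delta(t),\ \lambda(t),\ \rho(at),\ \delta(at)$ now gives
  \[
    \angle(\delta(t),\delta(at)) \le \frac{\omega}{2} + \omega + \frac{\omega}{2} \le \frac{2\pi}{3},
  \]
  contradicting~\eqref{deltaangle}.
\end{proof}

\subsection{The case $k = 0$ and $n \ge 4$}

The factors need not be isomorphic, so no symmetry is available to determine the lengths of twists.
We show that no choice of lengths is possible.

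\begin{prop}\label{fourfactors}
  If $G = A_1 * A_2 * A_3 * A_4$, then $\Gamma$ has no tame action.
\end{prop}

\begin{proof}
  Suppose it has one. Choose nontrivial elements $a_i \in A_i$.
  For $\{i,j,l,m\} = \{1,2,3,4\}$, put
  \[
    e^m_{ij} = \chi_m(a_ia_j), \qquad \tau_{ij} = e^l_{ij}\,e^m_{ij}.
  \]
  We represent the outer class $\tau_{ij}$ by the automorphism
  that is $\ad(a_ia_j)$ on $A_i * A_j$ and the identity on $A_l * A_m$.

  \emph{Step 1: lengths of twists.}
  By Lemmas~\ref{leaflemma} and~\ref{threefactors},
  $e^m_{ij}$ acts hyperbolically on the tree fixed by $\chi_l(A_j)$.
  So $\|e^m_{ij}\| > 0$, by (T2) applied to this element and its inverse.
  Each $\chi_m(a_i)$ has length zero by (T1).
  Since $e^l_{ij}$ commutes with $\chi_m(a_i)$ and $\chi_m(a_j)$, we get $\langle e^l_{ij},e^m_{ij} \rangle = 0$. Hence
  \begin{equation}\label{pythagoras}
    \|\tau_{ij}\|^2 = \|e^l_{ij}\|^2 + \|e^m_{ij}\|^2, \qquad
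    \langle \tau_{ij},e^m_{ij} \rangle = \|e^m_{ij}\|^2.
  \end{equation}
  These lengths are symmetric in $i$ and $j$, because $a_ia_j$ and $a_ja_i$ are conjugate.

  \emph{Step 2: a lantern relation.}
  Let $H = A_1 * A_2 * A_3$, and write $a,b,d$ for $a_1,a_2,a_3$. Put $z = \chi_4(abd)$.
  Its length is unchanged when $a,b,d$ are permuted cyclically.
  By~\eqref{conjugation}, $\tau_{12}$ commutes with $\chi_4(ab)$ and $\chi_4(d)$,
  and $\tau_{23}$ commutes with $\chi_4(a)$ and $\chi_4(bd)$. So both commute with $z$, and
  \begin{equation}\label{ztau}
    \langle z,\tau_{12} \rangle = \|e^4_{12}\|^2, \qquad \langle z,\tau_{23} \rangle = \|e^4_{23}\|^2.
  \end{equation}
  Similarly $\tau_{31}$ commutes with $\chi_4(dab)$ and pairs with it to give $\|e^4_{31}\|^2$.
  Conjugating, we see that $\tau' = \chi_4(d)^{-1}\tau_{31}\chi_4(d)$ commutes with $z$
  and that $\langle z,\tau' \rangle = \|e^4_{31}\|^2$.

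  Let $\phi$ be $\ad(a_i)$ on $A_i$ for $i = 1,2,3$ and the identity on $A_4$.
  It commutes with $z$ and fixes a point of $L$, so $\langle z,\phi \rangle = 0$.
  In $\aut(H)$ we have
  \[
    \tau_{12}\tau_{23} = \ad(abd)\,\ad(d)^{-1}\tau_{31}^{-1}\ad(d)\,\phi.
  \]
  Indeed, both sides restrict to $\ad(ab)$ on $A_1$, to $\ad(aba^{-1}dab)$ on $A_2$,
  and to $\ad(aba^{-1}d)$ on $A_3$.
  For $w \in H$, the extension of $\ad(w)|_H$ by the identity on $A_4$ has outer class $\chi_4(w)$.
  So $\tau_{12}\tau_{23} = z\,\tau'^{-1}\phi$ in $\Gamma$. Pairing with $z$ gives
  \begin{equation}\label{lantern}
    \|z\|^2 = \|e^4_{12}\|^2 + \|e^4_{23}\|^2 + \|e^4_{31}\|^2.
  \end{equation}

  \emph{Step 3: the triangle inequality.}
  For $p \in \{12,23,31\}$, define $x_p > 0$ and $\alpha_p,\gamma_p \in (0,\pi/2)$ by
  \[
    x_p = \frac{\|e^4_p\|}{\|z\|}, \qquad
    \sin\gamma_p = \frac{\|e^4_p\|}{\|\tau_p\|}, \qquad
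    \sin\alpha_p = x_p\sin\gamma_p.
  \]
  By~\eqref{lantern}, $\sum_p x_p^2 = 1$. By~\eqref{pythagoras} and~\eqref{ztau},
  \[
    \angle(\tau_{12},z) = \tfrac{\pi}{2} - \alpha_{12}, \quad
    \angle(\tau_{23},z) = \tfrac{\pi}{2} - \alpha_{23}, \quad
    \angle(\tau_{23},e^1_{23}) = \gamma_{23}, \quad
    \angle(\tau_{12},e^3_{12}) = \gamma_{12}.
  \]
  Take $K = \chi_4(A_3)$, so that $L^K$ is the tree $L(H)$ by Lemma~\ref{leaflemma}.
  Both $\tau_{12}$ and $e^1_{23}$ preserve $H$ and fix $A_3$ and $A_4$ pointwise.
  So they commute with $K$, and they act on $L(H)$ as $\chi_3(a_1a_2)$ and $\chi_1(a_2a_3)$.
  By Lemma~\ref{threefactors} and (T2), $\angle(\tau_{12},e^1_{23}) = \pi$.
  The chain $\tau_{12},\ z,\ \tau_{23},\ e^1_{23}$ then gives
  \[
    \pi \le \left(\tfrac{\pi}{2} - \alpha_{12}\right) + \left(\tfrac{\pi}{2} - \alpha_{23}\right) + \gamma_{23},
  \]
  that is, $\alpha_{12} + \alpha_{23} \le \gamma_{23}$.
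  In the same way, $K = \chi_4(A_1)$ and the chain $\tau_{23},\ z,\ \tau_{12},\ e^3_{12}$
  give $\alpha_{12} + \alpha_{23} \le \gamma_{12}$.
  Permuting $1,2,3$ cyclically, we conclude that
  \begin{equation}\label{keyinequality}
    \alpha_p + \alpha_q \le \min(\gamma_p,\gamma_q) \qquad\text{for all } p \ne q.
  \end{equation}

  \emph{Step 4: counting.}
  Name the three indices $p,q,r$ so that $x_r$ is smallest, and put $\zeta = \alpha_p + \alpha_q < \pi/2$.
  By~\eqref{keyinequality}, $\sin\alpha_p \ge x_p\sin\zeta$ and $\sin\alpha_q \ge x_q\sin\zeta$. Therefore
  \[
    \sin^2\zeta = \sin^2\alpha_p + \sin^2\alpha_q + 2\sin\alpha_p\sin\alpha_q\cos\zeta
    \ge \bigl(x_p^2 + x_q^2 + 2x_px_q\cos\zeta\bigr)\sin^2\zeta.
  \]
  It follows that $2x_px_q\cos\zeta \le x_r^2 \le x_px_q$, so $\zeta \ge \pi/3$.
  By~\eqref{keyinequality} again, $\gamma_p,\gamma_q \ge \pi/3$.
  In other words, at least two of the three ratios $\|e^4_{ij}\|^2/\|\tau_{ij}\|^2$ are at least $3/4$.

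  The same holds with any index $m$ in place of $4$.
  So at least eight of the twelve ratios $\|e^m_{ij}\|^2/\|\tau_{ij}\|^2$ are at least $3/4$.
  But by~\eqref{pythagoras} the twelve ratios fall into six pairs, each with sum $1$. This is a contradiction.
\end{proof}

\begin{cor}
  If $k = 0$ and $n \ge 4$, then $\Gamma$ has no tame action.
\end{cor}

\begin{proof}
  We induct on $n$. Suppose $n \ge 5$ and $\Gamma(G)$ acts tamely on $X$.
  Take $H$ and $K$ as in Lemma~\ref{leaflemma}. By (T1), the closed convex set $X^K$ is nonempty.
  Each element of $\Gamma(H)$ has a representative fixing $A_1$ pointwise,
  unique up to $\ad(a)$ with $a$ central in $A_1$.
  Its extension by the identity on $A_n$ commutes with $K$, and its outer class is well defined modulo $K$.
  This gives a homomorphism $\Gamma(H) \to N(K)/K$.
  Hence $\Gamma(H)$ acts on $X^K$, and it acts on $L^K = L(H)$ in the usual way.

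  Given $K' \le \Gamma(H)$, let $\widehat{K} \le N(K)$ be the preimage of its image in $N(K)/K$.
  Then $L^{\widehat{K}} = L(H)^{K'}$ and $X^{\widehat{K}} = (X^K)^{K'}$,
  and lifts of elements normalizing $K'$ normalize $\widehat{K}$.
  So the action of $\Gamma(H)$ on $X^K$ is tame, contrary to the inductive hypothesis.
\end{proof}

Together with Proposition~\ref{tame}, the three cases complete the proof of Theorems~\ref{thmA} and~\ref{thmB}.
We have in fact ruled out geometric actions of the pure subgroup $\Gamma$, and this has a further consequence.

\begin{cor}\label{autcor}
  If the $A_i$ are finite and $(n,k) \notin \mathcal{E}$, then $\aut(G)$ is not CAT$(0)$.
\end{cor}

\begin{proof}
  By~\cite{Gersten} we may assume $n \ge 1$.
  Suppose $\aut(G)$ acts geometrically on $X$, and let $K = \ad(A_1)$.
  The pure automorphisms fixing $A_1$ pointwise have finite index in $N(K)$,
  so they act geometrically on $X^K$ by Lemma~\ref{geometric}.
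  They map onto $\Gamma$ with kernel contained in $K$.
  Thus $\Gamma$ acts geometrically on $X^K$, which is impossible.
\end{proof}

\section{The proof of Theorems~\ref{thmC} and~\ref{thmD}}\label{virtualsection}

\begin{proof}[Proof of Theorem~\ref{thmC}]
  If $n = 0$, the Dehn function of $\out(G)$ is exponential~\cite{BV12,HandelMosher},
  whereas CAT$(0)$ groups satisfy a quadratic isoperimetric inequality.
  So assume $n \ge 1$, and suppose some finite-index subgroup $\Lambda$ acts geometrically on a CAT$(0)$ space $X$.
  We may take $\Lambda$ to be a normal subgroup of $\Gamma$.

  \emph{The case $k \ge 1$.}
  Induce the action to an action of $\Gamma$ on a product of $[\Gamma:\Lambda]$ copies of $X$.
  Finite subgroups have fixed points, so (T1) holds.
  An element of infinite order has a power in $\Lambda$, so it has positive length.
  This contradicts Proposition~\ref{gersten} and Lemma~\ref{twistlemma}.

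  \emph{The case $k = 0$ and $n \ge 5$.}
  In a CAT$(0)$ group, the centralizer of a finitely generated subgroup is finitely generated and undistorted;
  see~\cite{AlonsoBridson} or~\cite[Chapter III.$\Gamma$.4]{BH}.
  Let $H = A_1 * A_2 * A_3$.
  Choose a finite-index normal subgroup $H_0$ of $H$ with $\chi_4(H_0), \chi_5(H_0) \le \Lambda$.
  Let $Z$ be the centralizer of $\chi_5(H_0)$ in $\Lambda$. It contains $\chi_4(H_0)$.

  For $m = 4,5$, every element of $\Gamma$ has a representative preserving $A_m$, unique up to $\ad(A_m)$.
  Killing $A_4,\ldots,A_n$ therefore gives homomorphisms $\pi_m\colon \Gamma \to \aut(H)$.
  They agree modulo inner automorphisms, and $\pi_m(\chi_m(w)) = \ad(w)$.
  If $g \in Z$, then $\pi_5(g)$ commutes with $\ad(H_0)$ and so fixes $H_0$ pointwise.
  Since $H_0$ is normal with trivial centralizer, $\pi_5(g) = 1$.
  So $\pi_4$ maps $Z$ into $\ad(H) \cong H$.
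  As $Z$ is finitely generated and undistorted, there is a constant $C$ such that word lengths satisfy
  \begin{equation}\label{undistorted}
    |w|_H \le C\,|\chi_4(w)|_\Gamma + C \qquad\text{for all } w \in H_0.
  \end{equation}

  We now violate~\eqref{undistorted}. Choose nontrivial $a_i \in A_i$, and let $S$ be the $H$-tree $v_2$.
  Let $\psi$ be a pure automorphism of $H$, and let $\{i,l,m\} = \{1,2,3\}$.
  Suppose the vertices $p_i,p_l,p_m$ of $S$ fixed by $\psi(A_i),\psi(A_l),\psi(A_m)$
  lie in this order on a geodesic, with consecutive distances $r,r'$.
  Replacing $\psi$ by $\psi\chi_l(a_m)$ moves $p_l$ to $p_l' = \psi(a_m)^{-1}p_l$.
  Edge stabilizers are trivial, so $p_l',p_m,p_i$ lie in this order on a geodesic,
  with consecutive distances $r',r+r'$.
  Start from the identity, where $r = r' = 1$.
  After $j$ steps we have a product $\psi$ of $j$ such twists and a pair $i \ne l$
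  for which the translation length of $\psi(a_ia_l)$ on $S$ is exponential in $j$.

  Let $N = [H:H_0]$ and $w = \psi(a_ia_l)^N \in H_0$. Then $|w|_H$ is exponential in $j$.
  By~\eqref{conjugation}, however, $\chi_4(w) = \psi\,\chi_4((a_ia_l)^N)\,\psi^{-1}$ has length $O(j)$ in $\Gamma$.
  This contradicts~\eqref{undistorted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
  Let $M$ be the group of orientation-preserving mapping classes of the five-punctured sphere,
  which may permute the punctures. Let $\sigma_1,\ldots,\sigma_4$ be the standard half-twists.
  The stabilizer of the fifth puncture has index five and is the copy of $\overline{B}_4$
  generated by $\sigma_1,\sigma_2,\sigma_3$.
  It is CAT$(0)$ by~\cite{Brady}; see also~\cite{PRW}.
  By~\cite{DFG}, the formulas~\eqref{braidaction} embed it in $\aut(F_2)$.

  Suppose $M$ acts geometrically on a CAT$(0)$ space $X$.
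  The involution $\iota = (\sigma_1\sigma_3\sigma_2)^2$ fixes only the fifth puncture,
  so its centralizer $Z$ in $M$ lies in $\overline{B}_4$.
  As an automorphism of $F_2$, $\iota$ inverts both elements of the basis $t,\ s^{-1}t$,
  and so fixes no nontrivial element.
  Hence $Z$ contains no nontrivial inner automorphism, and it embeds in $\out(F_2) = \GL_2(\mathbb{Z})$.

  The group $Z$ acts geometrically on $X^\iota$ by Lemma~\ref{geometric}(1).
  It is therefore finitely generated and virtually free, and acts geometrically on a tree.
  As in Section~\ref{ranktwosection}, the elements $\sigma_2$ and $\sigma_1\sigma_3$ of $Z$
  and their commutator have infinite order.
  So Lemma~\ref{geometric}(2) gives $\angle(\sigma_2,\sigma_1\sigma_3) = \pi$.
  Since $\sigma_1\sigma_3^{-1}$ also has infinite order,
  Proposition~\ref{braid} gives $\cos\angle(\sigma_1,\sigma_3) \le -1/2$.

  On the other hand, $(\sigma_3\sigma_4)^3 = \sigma_1^2$ in $M$:
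  both are the Dehn twist about the curve separating the first two punctures from the other three.
  The elements $\sigma_3$ and $\sigma_4$ are conjugate within the centralizer of $\sigma_1$.
  Pairing the relation with $\sigma_1$ gives $6\langle \sigma_1,\sigma_3 \rangle = 2\|\sigma_1\|^2$.
  Thus $\cos\angle(\sigma_1,\sigma_3) = 1/3$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlonsoBridson}
J.~M. Alonso and M.~R. Bridson, \emph{Semihyperbolic groups},
Proc. London Math. Soc. (3) 70 (1995), 56--114.

\bibitem{AHV}
N. Andrew, S. Hughes and M. Valiunas,
\emph{Outer automorphisms of HNN extensions of abelian groups}, arXiv:2610.28750.

\bibitem{Brady}
T. Brady, \emph{Artin groups of finite type with three generators},
Michigan Math. J. 47 (2000), 313--324.

\bibitem{Bridson}
M.~R. Bridson, \emph{Semisimple actions of mapping class groups on CAT$(0)$ spaces}, arXiv:0908.0685.

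\bibitem{BH}
M.~R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature},
Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{BV95}
M.~R. Bridson and K. Vogtmann, \emph{On the geometry of the automorphism group of a free group},
Bull. London Math. Soc. 27 (1995), 544--552.

\bibitem{BV12}
M.~R. Bridson and K. Vogtmann, \emph{The Dehn functions of $\out(F_n)$ and $\aut(F_n)$},
Ann. Inst. Fourier 62 (2012), 1811--1817.

\bibitem{Brown}
K.~S. Brown, \emph{Cohomology of groups}, Grad. Texts in Math. 87, Springer, 1982.

\bibitem{Clay}
M. Clay, \emph{Deformation spaces of $G$-trees and automorphisms of Baumslag--Solitar groups},
Groups Geom. Dyn. 3 (2009), 39--69.

\bibitem{CrispPaoluzzi}
J. Crisp and L. Paoluzzi, \emph{On the classification of CAT$(0)$ structures for the $4$-string braid group},
Michigan Math. J. 53 (2005), 133--163.

\bibitem{Cunningham}
C. Cunningham, \emph{The geometry of outer automorphism groups of universal right-angled Coxeter groups},
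arXiv:1910.13572.

\bibitem{DFG}
J.~L. Dyer, E. Formanek and E.~K. Grossman, \emph{On the linearity of automorphism groups of free groups},
Arch. Math. 38 (1982), 404--409.

\bibitem{Gersten}
S.~M. Gersten, \emph{The automorphism group of a free group is not a CAT$(0)$ group},
Proc. Amer. Math. Soc. 121 (1994), 999--1002.

\bibitem{GuirardelLevitt}
V. Guirardel and G. Levitt, \emph{The outer space of a free product},
Proc. London Math. Soc. (3) 94 (2007), 695--714.

\bibitem{HandelMosher}
M. Handel and L. Mosher, \emph{Lipschitz retraction and distortion for subgroups of $\out(F_n)$},
Geom. Topol. 17 (2013), 1535--1579.

\bibitem{KapovichLeeb}
M. Kapovich and B. Leeb, \emph{Actions of discrete groups on nonpositively curved spaces},
Math. Ann. 306 (1996), 341--352.

\bibitem{KarlssonMargulis}
A. Karlsson and G.~A. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces},
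Comm. Math. Phys. 208 (1999), 107--123.

\bibitem{LymanThesis}
R.~A. Lyman, \emph{Train tracks on graphs of groups and outer automorphisms of hyperbolic groups},
Ph.D. thesis, Tufts University, 2020, arXiv:2005.00164.

\bibitem{Lyman}
R.~A. Lyman, \emph{When is the Outer Space of a free product CAT$(0)$?}, arXiv:2209.04711.

\bibitem{PRW}
A. Piggott, K. Ruane and G.~S. Walsh,
\emph{The automorphism group of the free group of rank two is a CAT$(0)$ group}, arXiv:0809.2034.

\bibitem{Ruane}
K. Ruane, \emph{Dynamics of the action of a CAT$(0)$ group on the boundary},
Geom. Dedicata 84 (2001), 81--99.

\end{thebibliography}
\end{document}
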